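\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Weil}{\mathscr{W}}
\newcommand{\Wild}{\mathscr{P}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
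\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tth}{\widetilde{\theta}}
\newcommand{\tft}{\widetilde{\ft}}
\newcommand{\one}{\mathbf{1}}

\title{A ramification theorem for $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a symplectic, special orthogonal or unitary group over a non-archimedean local field of odd residual characteristic $p$. We compute the restriction to wild inertia of the Langlands parameter of every irreducible representation of $G$ in terms of its endo-parameter. This extends to all these groups the ramification theorem of Blondel--Henniart--Stevens for symplectic groups. We deduce that the local Langlands correspondence for $G$ preserves depth, for every odd $p$. The main step is a factorization of Plancherel measures, which we obtain by transferring a semisimple character to infinity in the building of a centralizer.
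\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Endo-classes were introduced by Bushnell--Henniart \cite{BH96} to compare the simple characters of Bushnell--Kutzko \cite{BK93} across all general linear groups over a non-archimedean local field. Their arithmetic meaning is given by the \emph{ramification theorem} of \cite{BH03}: two cuspidal representations have the same endo-class if and only if their Langlands parameters have a common component on wild inertia. For classical groups in odd residual characteristic, semisimple characters were constructed by Stevens \cite{St05}, extended by Dat \cite{Dat09} and Miyauchi--Stevens \cite{MiSt}, and classified up to intertwining by the endo-parameters of Kurinczuk--Skodlerack--Stevens \cite{KSS}. Helm--Kurinczuk--Skodlerack--Stevens \cite{HKSS1,HKSS2} have since shown that endo-parameters index the blocks over $\overline{\mathbb Z}[1/p]$.

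It is conjectured in the introduction of \cite{KSS} that endo-parameters of classical groups also describe wild inertia. For symplectic groups a ramification theorem was proved by Blondel--Henniart--Stevens \cite{BHS}, by computing reducibility points from Hecke algebras of covers; see also \cite{HKSS2}. For orthogonal and unitary groups we know only of results for special families, such as cuspidal representations of depth zero \cite{LS} and certain cuspidal representations of unitary groups \cite{Tam,BT}. For tame groups and large $p$, Dat--Fintzen \cite{DF} construct a parametrization of blocks by wild inertia parameters.

Here we prove the ramification theorem for all irreducible representations of all symplectic, special orthogonal and unitary groups, quasi-split or not. We fix an extension $F/F_0$ of degree at most two of non-archimedean local fields of odd residual characteristic $p$, an $\varepsilon$-hermitian space $V$ over $F$, and the connected isometry group $G$ of $V$.

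\subsection{The ramification theorem}
An endo-parameter $\ft$ for $G$ lifts to an endo-parameter $\tft$ for $\GL_F(V)$, called its \emph{unrefined} endo-parameter. Squaring semisimple characters gives another one, $\tft^{\,2}$. To any endo-parameter $\fu$ for $\GL_F(V)$, the theorem of Bushnell--Henniart attaches a representation $\varrho(\fu)$ of the wild inertia group $\Wild_F$.

For an irreducible representation $\pi$ of $G$, let $\phi_\pi$ be its Langlands parameter, viewed as a representation of the Weil group of $F$ through the standard representation of the dual group. We use only two properties of $\pi\mapsto\phi_\pi$, stated in \S\ref{ss:LLC}: it is compatible with Plancherel measures, and the trivial representation has a tame parameter. The correspondences constructed in characteristic zero by Arthur, Mok and others have both properties.

\begin{theorem}[see Theorem \ref{thm:main}]\label{thm:introA}
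Let $\pi$ be an irreducible representation of $G$ with endo-parameter $\ft$. Then
\[
\begin{array}{rcll}
\phi_\pi|_{\Wild_F}&\simeq&\varrho(\tft^{\,2})&\text{if $G$ is unitary or even orthogonal,}\\[2pt]
\phi_\pi|_{\Wild_F}\oplus\one&\simeq&\varrho(\tft^{\,2})&\text{if $G$ is odd orthogonal,}\\[2pt]
\phi_\pi|_{\Wild_F}&\simeq&\varrho(\tft^{\,2})\oplus\one&\text{if $G$ is symplectic.}
\end{array}
\]
In particular, two irreducible representations of $G$ have the same unrefined endo-parameter if and only if their parameters are isomorphic on $\Wild_F$.
\end{theorem}

The conjecture of \cite{KSS} has a second part, which matches the Witt types in $\ft$ with characters of a component group. We do not prove that part, and we do not treat quaternionic forms.

\subsection{Preservation of depth}
Depths of representations of classical groups and of their parameters were compared by Ganapathy--Varma \cite{GV} and Oi \cite{Oi} when $p$ is large relative to the rank. Theorem \ref{thm:introA} removes this restriction.

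\begin{theorem}[see Theorem \ref{thm:depth}]
For every odd $p$, the depth of an irreducible representation of $G$ equals the depth of its Langlands parameter.
\end{theorem}

\subsection{Plancherel measures}
Let $\rho$ be an irreducible cuspidal representation of $\GL_F(W)$. We regard $\GL_F(W)\times G$ as a Levi subgroup of a classical group, $\GL_F(W)\times\GL_F(V)$ as a Levi subgroup of $\GL_F(W\oplus V)$, and $\GL_F(W)$ as a Siegel Levi subgroup. Each has a Plancherel measure $\mu$. The following result does not use the Langlands correspondence for $G$, and holds in any characteristic.

\begin{theorem}[see Theorem \ref{thm:factor}]\label{thm:introC}
Let $\pi$ have endo-parameter $\ft$, and let $\Pi$ be an irreducible representation of $\GL_F(V)$ with endo-parameter $\tft^{\,2}$. Suppose that the endo-class of $\rho$ is not conjugate-self-dual and does not occur in $\tft^{\,2}$. Then, for compatible Haar measures,
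\[
\mu(\rho\otimes\pi)=\mu(\rho\otimes\Pi)\,\mu(\rho).
\]
\end{theorem}

\subsection{Structure of the paper}
Sections \ref{sec:prelim} and \ref{sec:endo} state the results that we quote. Section \ref{sec:infinity} loosely echoes the main idea of \cite[\S5]{HKSS1}. There, a semisimple character is transferred along a path in the building of its centralizer until a vertex is reached. We follow a ray to infinity instead, where the character becomes a character of a subgroup of a parabolic subgroup. This controls the support of eigenvectors in induced representations and expresses the Plancherel measure as a product of two volumes. The support statement is related to the theory of covers \cite{BK98} and to results of S\'echerre--Stevens \cite{SS}. The computation of Plancherel constants as volumes goes back to Bushnell--Henniart--Kutzko \cite{BHK}, for general linear groups.

In Section \ref{sec:factor} we prove Theorem \ref{thm:introC} by observing that the volumes for the three groups come from the same lattices. In Section \ref{sec:ram} we turn it into an equality of Swan conductors, which determines $\phi_\pi$ on $\Wild_F$. The principle that conductors of pairs measure distance between wild parameters is due to Heiermann \cite{Hei}; see also \cite{BH17}. Parameters are usually recovered from the \emph{poles} of Plancherel measures, as in \cite{GS,BHS}. We use only those $\rho$ for which there are no poles, and so need neither beta extensions nor Hecke algebras. Appendix \ref{app} shows that there are enough such $\rho$.

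\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Let $q$ be the cardinality of the residue field of $F$, and $\Weil_F$ the Weil group of $F$. For $u>0$, let $\Weil_F^u$ be the ramification subgroup in the upper numbering. These groups are normal in $\Weil_{F_0}$, and their union is dense in $\Wild_F$.

All representations are smooth and complex. Representations of $\Weil_F$ are finite-dimensional and semisimple. We replace a Weil--Deligne representation by its underlying representation of $\Weil_F$, which does not change its $\gamma$-factors. We write $\tau^\vee$ for the dual of $\tau$. We write $\tau^*$ for the conjugate of $\tau^\vee$ by an element of $\Weil_{F_0}\setminus\Weil_F$, with $\tau^*=\tau^\vee$ if $F=F_0$. Two representations are \emph{wildly disjoint} if their restrictions to $\Wild_F$ have no common component. The Swan conductor is
\begin{equation}\label{eq:swan}
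\sw(\tau)=\int_0^\infty\codim\tau^{\Weil_F^u}\,du.
\end{equation}

For a character $\vartheta$ of a subgroup $Q$ of a group $L$, and $g\in L$, let ${}^g\vartheta$ be the character $x\mapsto\vartheta(g^{-1}xg)$ of $gQg^{-1}$. The \emph{intertwining} $I_L(\vartheta)$ is the set of $g$ such that ${}^g\vartheta$ and $\vartheta$ agree on $gQg^{-1}\cap Q$.

\subsection{Classical groups}\label{ss:groups}
Let $V\ne0$ carry a non-degenerate $\varepsilon$-hermitian form relative to $F/F_0$. Let $G$ be its isometry group, or its special orthogonal group in the orthogonal case, and put $\tG=\GL_F(V)$. For any such space, $\sigma$ denotes the involution $g\mapsto\bar g^{-1}$ of the general linear group and the involution $X\mapsto-\bar X$ of the endomorphism algebra, where the bar is the adjoint.

Let $W\neq0$ be an $F$-vector space. Form the hyperbolic space $W\oplus W^*$ and its orthogonal sum $V'=W\oplus V\oplus W^*$ with $V$. We use three groups $G_i$. In each, $P_i=M_iN_i$ is the stabilizer of $W$, and $M_i\bar N_i$ is the opposite parabolic subgroup.
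\begin{itemize}
\item $G_1$ is the classical group of $V'$, and $M_1=\GL_F(W)\times G$.
\item $G_2=\GL_F(W\oplus V)$, and $M_2=\GL_F(W)\times\tG$.
\item $G_3$ is the classical group of $W\oplus W^*$, and $M_3=\GL_F(W)$.
\end{itemize}
We have $N_2=1+\Hom_F(V,W)$ and $N_3=1+\fz$, where $\fz=\Hom_F(W^*,W)^\sigma$. Put $\exp(Y)=1+Y+\frac12Y^2$. The map
\begin{equation}\label{eq:exp}
\Hom_F(V,W)\times\fz\longrightarrow N_1,\qquad (X,Z)\longmapsto\exp(X+\sigma(X)+Z),
\end{equation}
is a homeomorphism, and carries a product of Haar measures to a Haar measure. We fix Haar measures on $N_2$ and $N_3$, and give $N_1$ the resulting measure. We do the same for the groups $\bar N_i$.

\subsection{Plancherel measures}\label{ss:planch}
Let $L$ be the group of points of a connected reductive $F_0$-group, with opposite parabolic subgroups $P=MN$ and $\bar P=M\bar N$. Fix Haar measures on $N$ and $\bar N$, and write $i_P$ for normalized induction. Let $\omega$ be an irreducible representation of $M$. For unramified characters $\chi$ of $M$ in a suitable open cone, the integral
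\[
(J_{\bar P|P}f)(g)=\int_{\bar N}f(\bar ng)\,d\bar n
\]
converges and defines a morphism $i_P(\omega\chi)\to i_{\bar P}(\omega\chi)$. It extends to a rational function of $\chi$, as does $J_{P|\bar P}$. The composite $J_{P|\bar P}J_{\bar P|P}$ is a scalar, which we denote by $\mu(\omega\chi)^{-1}$. See \cite[\S\S IV.1, IV.3]{Wal}.

\subsection{Langlands parameters}\label{ss:LLC}
For an irreducible representation $\Pi$ of a general linear group over $F$, let $\phi_\Pi$ be its parameter \cite{LRS,HT,Hen}. Fix a non-trivial additive character $\psi$ of $F$. For representations $\tau,\phi$ of $\Weil_F$, put
\[
\Gamma(s,\tau,\phi)=\gamma(s,\tau\otimes\phi^\vee,\psi)\,\gamma(-s,\tau^\vee\otimes\phi,\psi^{-1}).
\]
If $\tau$ and $\phi$ are wildly disjoint, then the $L$-factors involved are trivial and the Artin conductor of $\tau\otimes\phi^\vee$ is the sum of its Swan conductor and its dimension. The functional equation of $\varepsilon$-factors then gives
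\begin{equation}\label{eq:Gamma}
\Gamma(s,\tau,\phi)=q^{\sw(\tau\otimes\phi^\vee)+k\dim\tau\dim\phi},
\end{equation}
where the integer $k$ depends only on $\psi$.

Let $\rho$ be an irreducible cuspidal representation of $\GL_F(W)$, and put $\rho_s=\rho|\det|^s$. By Shahidi \cite{Sh} (and \cite{HL} in positive characteristic), for every irreducible representation $\Pi$ of $\tG$ we have
\begin{equation}\label{eq:Shahidi}
\mu(\rho_s\otimes\Pi)=C\cdot\Gamma(s,\phi_\rho,\phi_\Pi)
\end{equation}
in $G_2$, with a constant $C\ne0$ independent of $\Pi$.

Let $d=\dim V+1$ if $G$ is symplectic, $d=\dim V-1$ if $G$ is odd orthogonal, and $d=\dim V$ otherwise. By a \emph{Langlands correspondence for $G$} we mean a map $\pi\mapsto\phi_\pi$, from irreducible representations of $G$ to $d$-dimensional representations of $\Weil_F$, with the following properties.
\begin{enumerate}[(L1)]
\item For all $W$ and $\rho$ as above there is a non-zero rational function $C(\rho,s)$ of $q^{-s}$ such that, in $G_1$,
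\[
\mu(\rho_s\otimes\pi)=C(\rho,s)\,\Gamma(s,\phi_\rho,\phi_\pi)\qquad\text{for every irreducible }\pi.
\]
\item The parameter of the trivial representation of $G$ is trivial on $\Wild_F$.
\end{enumerate}

In characteristic zero, the local Langlands correspondence is constructed in \cite{Art,Mok} for quasi-split groups, and in \cite{KMSW,CZ1,CZ2,Ish} for the other forms. For unitary groups $\phi_\pi$ is the standard base change. Property (L1) is the compatibility of the correspondence with Plancherel measures; see \cite[Appendix B]{GI} for its formulation. Up to a constant, $C(\rho,s)$ is a product of two exterior square, symmetric square or Asai $\gamma$-factors of $\phi_\rho$. Property (L2) holds because the trivial representation has the parameter attached to the principal $\mathrm{SL}_2$, and $G$ splits over a tame extension. We take the existence of the correspondence from these works, and use nothing about it beyond (L1) and (L2).

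\section{Endo-parameters}\label{sec:endo}

\subsection{Semisimple characters}
Let $X$ be an $F$-vector space and $[\Lambda,n,0,\beta]$ a semisimple stratum in $\End_F(X)$. The idempotents of $F[\beta]$ decompose $X$ into \emph{blocks} $X^i$. Attached to the stratum are lattices $\fH^1\subseteq\fJ^1$ in $\End_F(X)$, closed under multiplication, and pro-$p$ groups $\widetilde H^1=1+\fH^1$ and $\widetilde J^1=1+\fJ^1$. There is also a set $\Cc(\Lambda,\beta)$ of \emph{semisimple characters} of $\widetilde H^1$, each normalized by $\widetilde J^1$ \cite[\S3]{St05}. We allow $\beta=0$, which gives the trivial character.

If $X$ is $\varepsilon$-hermitian and the stratum is self-dual, then $\fH^1$ and $\fJ^1$ are $\sigma$-stable. We write $H^1$ and $J^1$ for the intersections of $\widetilde H^1$ and $\widetilde J^1$ with the classical group. A semisimple character $\theta$ for the classical group is the restriction to $H^1$ of a $\sigma$-invariant $\tth\in\Cc(\Lambda,\beta)$, called a \emph{lift} of $\theta$. When both kinds of group are treated together, we omit the tildes for general linear groups.

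\begin{proposition}\label{prop:ss}
Let $\theta$ be a semisimple character for a general linear or classical group $L$ acting on $X$, attached to $(\Lambda,\beta)$.
\begin{enumerate}[(i)]
\item We have $I_L(\theta)=J^1L_\beta J^1$, where $L_\beta$ is the centralizer of $\beta$.
\item Let $X=\bigoplus_jX_j$ be a decomposition into $\beta$-stable subspaces which splits $\Lambda$, self-dual if $L$ is classical. Then $\fH^1$ and $\fJ^1$ are the direct sums of their intersections with the spaces $\Hom_F(X_j,X_k)$. The groups $H^1$ and $J^1$ have Iwahori decompositions with respect to any pair of opposite parabolic subgroups $MN$, $M\bar N$ defined by the decomposition, and $\theta$ is trivial on $H^1\cap N$ and $H^1\cap\bar N$.
\item Suppose that $L=\GL_F(X)$ and that $X_j$ is as in (ii). The lattices attached to $(\Lambda\cap X_j,\beta|_{X_j})$ are the intersections of $\fH^1$ and $\fJ^1$ with $\End_F(X_j)$, and the restriction of $\theta$ to $\GL_F(X_j)$ is semisimple. If $X_j\cap X^i\ne0$, then the restrictions of $\theta$ to $\GL_F(X_j\cap X^i)$ and to $\GL_F(X^i)$ are simple characters with the same endo-class.
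\end{enumerate}
\end{proposition}

For (i) see \cite[Theorem 3.22]{St05} and \cite[Lemma 2.5]{MiSt}. For (ii) and (iii) see \cite[\S5]{St08} and \cite[\S3]{MiSt}.

\subsection{Endo-parameters and their squares}
We follow \cite{KSS} and \cite[\S3]{HKSS1}. An endo-parameter for $\GL_F(X)$ is a formal sum $\sum m_cc$ of simple endo-classes, with $m_c\geqslant0$ and $\sum m_c\deg c=\dim X$. The endo-parameter of a semisimple character is $\sum_i(\dim X^i/\deg c_i)c_i$, where $c_i$ is the endo-class of its restriction to the block $X^i$. For $\GL_F(X)$, and likewise for $G$, endo-parameters classify the intertwining classes of semisimple characters.

Every irreducible representation of either group contains a semisimple character (\cite{Dat09}, \cite[\S5]{HKSS1}). Any two that it contains intertwine, so it has a well-defined endo-parameter. Conversely, a semisimple character is contained in any irreducible quotient of the representation compactly induced from it.

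If $\theta$ has endo-parameter $\ft$ for $G$, the endo-parameter $\tft$ of a lift of $\theta$ depends only on $\ft$ \cite[\S3.3]{HKSS1}. The involution $\sigma$ acts on simple endo-classes, and $\tft$ is $\sigma$-stable.

As $p$ is odd, $\beta$ and $2\beta$ define the same lattices, and $\tth\mapsto\tth^2$ is a bijection $\Cc(\Lambda,\beta)\to\Cc(\Lambda,2\beta)$. It induces a permutation $c\mapsto c^2$ of the simple endo-classes, which preserves degrees and commutes with $\sigma$; see \cite{BHS}. We extend it additively to endo-parameters.

\subsection{Wild inertia for general linear groups}
The next statement combines the ramification theorem \cite[Theorem 8.2]{BH03} with the compatibility of endo-parameters with parabolic induction \cite[Theorem 1.1]{HKSS2}.

\begin{theorem}\label{thm:BH}
There are non-zero, pairwise disjoint representations $\varrho(c)$ of $\Wild_F$, indexed by the simple endo-classes $c$, with the following property. Extend $\varrho$ additively. If $\Pi$ is an irreducible representation of $\GL_F(X)$ with endo-parameter $\fu$, then $\phi_\Pi|_{\Wild_F}\simeq\varrho(\fu)$.
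\end{theorem}

If $\rho$ is cuspidal with endo-class $c$, then $\rho\circ\sigma$ has endo-class $\sigma(c)$ and parameter $\phi_\rho^*$. Hence $c\ne\sigma(c)$ if and only if $\phi_\rho$ and $\phi_\rho^*$ are wildly disjoint.

\subsection{Extension from a Levi subgroup}
We need the construction underlying parabolic induction of endo-parameters. See \cite[\S3.4]{HKSS1}, \cite[Proposition 5.1]{MiSt} and \cite[\S8]{Dat09}.

\begin{proposition}\label{prop:extend}
Let $\theta$ be a semisimple character for $G$, and $\theta_\rho$ a simple character contained in an irreducible cuspidal representation $\rho$ of $\GL_F(W)$. There is a semisimple character $\theta'$ for $G_1$, attached to a pair $(\Lambda',\beta')$, such that the decomposition $V'=W\oplus V\oplus W^*$ is $\beta'$-stable and splits $\Lambda'$, and the restriction of $\theta'$ to $M_1$ is $\theta_\rho\otimes\theta$.
\end{proposition}

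\section{Transfer to infinity}\label{sec:infinity}

Let $L$, $P=MN$ and $\bar P=M\bar N$ be as in \S\ref{ss:planch}. For a subgroup $Q$ of $L$ we put $Q_+=Q\cap N$, $Q_M=Q\cap M$ and $Q_-=Q\cap\bar N$.

\begin{definition}
Let $\vartheta$ be a character of a compact open subgroup $Q$ of $L$. The pair $(Q,\vartheta)$ is \emph{adapted to $P$} if
\begin{enumerate}[(i)]
\item $Q=Q_+Q_MQ_-$, and $\vartheta$ is trivial on $Q_+$ and $Q_-$;
\item $I_L(\vartheta)\subseteq Q_+\bar PQ$.
\end{enumerate}
We write $\vartheta_M$ for the restriction of $\vartheta$ to $Q_M$.
\end{definition}

\begin{lemma}\label{lem:support}
Let $(Q,\vartheta)$ be adapted to $P$, and let $\omega$ be an irreducible representation of $M$ containing $\vartheta_M$. Suppose that $f\in i_{\bar P}(\omega)$ satisfies $f(gx)=\vartheta(x)f(g)$ for all $g\in L$ and $x\in Q$. Then $f$ is supported in $\bar PQ$.
\end{lemma}

\begin{proof}
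Let $Q_\infty=Q_M\bar N$, a closed subgroup of $L$. Let $\vartheta_\infty$ be its character which extends $\vartheta_M$ and is trivial on $\bar N$. Choose a non-zero linear form $\lambda$ on the space of $\omega$ such that $\lambda\circ\omega(m)=\vartheta_M(m)\lambda$ for $m\in Q_M$.

Suppose that $f(g)\ne0$. Since $\omega$ is irreducible, we may multiply $g$ on the left by an element of $M$ so that $\lambda(f(g))\ne0$. This does not affect whether $g$ lies in $\bar PQ$. For $b\in Q_\infty\cap gQg^{-1}$, computing $\lambda(f(bg))$ in two ways gives
\begin{equation}\label{eq:agree}
\vartheta_\infty(b)={}^g\vartheta(b).
\end{equation}

Choose $z$ in the centre of $M$ such that the groups $U_k=z^kQ_+z^{-k}$ shrink to $\{1\}$ as $k\to\infty$. Put $Q_k=z^kQz^{-k}$ and $\vartheta_k={}^{z^k}\vartheta$. Every element of $Q_k$ has the form $ub$, with $u\in U_k$ and $b\in Q_\infty$, and then $\vartheta_k(ub)=\vartheta_\infty(b)$.

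We claim that $\vartheta_k$ and ${}^g\vartheta$ agree on $Q_k\cap gQg^{-1}$ for all large $k$. If not, then for infinitely many $k$ they differ at some element $x_k=u_kb_k$ of this group. By compactness we may assume that $x_k$ converges to some $x\in gQg^{-1}$. As $u_k\to1$, also $b_k\to x$, so $x\in Q_\infty$. The characters $\vartheta_\infty$ and ${}^g\vartheta$ are locally constant. For large $k$ in our sequence, \eqref{eq:agree} therefore gives
\[
\vartheta_k(x_k)=\vartheta_\infty(b_k)=\vartheta_\infty(x)={}^g\vartheta(x)={}^g\vartheta(x_k),
\]
a contradiction.

Thus $z^{-k}g$ intertwines $\vartheta$ for large $k$, and so $g\in z^kQ_+\bar PQ=U_k\bar PQ$. The set $\bar PQ$ is closed, because $Q$ is compact. Letting $k\to\infty$, we obtain $g\in\bar PQ$.
\end{proof}

\begin{proposition}\label{prop:volume}
Under the hypotheses of Lemma \ref{lem:support}, for every unramified character $\chi$ of $M$ we have $\mu(\omega\chi)^{-1}=\vol(Q_+)\vol(Q_-)$.
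\end{proposition}

\begin{proof}
Let $v\ne0$ be a vector of $\omega$ on which $Q_M$ acts by $\vartheta_M$. Since $P\cap Q=Q_MQ_+$, there is a unique $f_\chi\in i_P(\omega\chi)$ which is supported in $PQ$, transforms by $\vartheta$ under right translation by $Q$, and has $f_\chi(1)=v$. Define $\bar f_\chi\in i_{\bar P}(\omega\chi)$ in the same way, with $\bar P$ in place of $P$. Both depend algebraically on $\chi$.

Suppose that $J_{\bar P|P}$ converges at $\chi$. We have $\bar N\cap PQ=Q_-$, so $(J_{\bar P|P}f_\chi)(1)=\vol(Q_-)v$. The function $J_{\bar P|P}f_\chi$ transforms by $\vartheta$ under $Q$, so it is supported in $\bar PQ$ by Lemma \ref{lem:support}, applied to $\omega\chi$. Therefore
\[
J_{\bar P|P}f_\chi=\vol(Q_-)\bar f_\chi.
\]
Similarly $N\cap\bar PQ=Q_+$, so $(J_{P|\bar P}\bar f_\chi)(1)=\vol(Q_+)v$ where $J_{P|\bar P}$ converges. Both identities extend to identities of rational functions of $\chi$. We conclude by evaluating $J_{P|\bar P}J_{\bar P|P}f_\chi$ at $1$.
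\end{proof}

\begin{corollary}\label{cor:volume}
Let $L$, $\theta$, $M$, $N$ and $\bar N$ be as in Proposition \ref{prop:ss}(ii), and suppose that $L_\beta\subseteq M$. If $\omega$ is an irreducible representation of $M$ containing $\theta|_{H^1\cap M}$, then, for every unramified $\chi$,
\[
\mu(\omega\chi)^{-1}=\vol(J^1\cap N)\,\vol(H^1\cap\bar N).
\]
\end{corollary}

\begin{proof}
Put $Q=H^1(J^1\cap N)$. The group $J^1$ normalizes $\theta$, and $\theta$ is trivial on $H^1\cap N$. Hence $\theta$ extends to a character $\vartheta$ of $Q$ which is trivial on $J^1\cap N$. By Proposition \ref{prop:ss}(ii) we have $Q=Q_+Q_MQ_-$, with
\[
Q_+=J^1\cap N,\qquad Q_M=H^1\cap M,\qquad Q_-=H^1\cap\bar N,
\]
and $\vartheta$ is trivial on $Q_\pm$. Moreover $J^1=Q_+(J^1\cap\bar P)=(J^1\cap\bar P)Q_+$, so
\[
I_L(\vartheta)\subseteq I_L(\theta)=J^1L_\beta J^1\subseteq Q_+\bar PQ_+.
\]
Thus $(Q,\vartheta)$ is adapted to $P$, and Proposition \ref{prop:volume} applies.
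\end{proof}

\begin{remark}
In this situation the element $z$ in the proof of Lemma \ref{lem:support} commutes with $\beta$. The characters ${}^{z^k}\theta$ are the transfers of $\theta$ to the lattice sequences $z^k\Lambda$, which lie on a ray in the building of $L_\beta$.
\end{remark}

\section{Factorization of Plancherel measures}\label{sec:factor}

\begin{definition}
Let $\ft$ be an endo-parameter for $G$. An irreducible cuspidal representation $\rho$ of $\GL_F(W)$ is \emph{in general position} with respect to $\ft$ if $\phi_\rho$ is wildly disjoint from $\phi_\rho^*$ and from $\varrho(\tft^{\,2})$.
\end{definition}

Write the endo-class of $\rho$ as $c^2$. By Theorem \ref{thm:BH}, the definition says that $c\ne\sigma(c)$ and that $c$ does not occur in $\tft$. Then $\sigma(c)$ does not occur in $\tft$ either, as $\tft$ is $\sigma$-stable.

\begin{theorem}\label{thm:factor}
Let $\pi$ be an irreducible representation of $G$ with endo-parameter $\ft$, and $\Pi$ an irreducible representation of $\tG$ with endo-parameter $\tft^{\,2}$. Let $\rho$ be in general position with respect to $\ft$. Then the Plancherel measures in $G_1$, $G_2$ and $G_3$ satisfy
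\[
\mu(\rho_s\otimes\pi)=\mu(\rho_s\otimes\Pi)\,\mu(\rho_s),
\]
and each of the three is a positive constant.
\end{theorem}

\begin{proof}
Choose a semisimple character $\theta$ in $\pi$ and a simple character $\theta_\rho$ in $\rho$. Let $\theta'$, $\Lambda'$ and $\beta'$ be given by Proposition \ref{prop:extend}. Let $\fH^1\subseteq\fJ^1$ be the associated lattices in $\End_F(V')$, and $\tth'\in\Cc(\Lambda',\beta')$ the lift of $\theta'$. If $X$ is a sum of some of $W$, $V$ and $W^*$, we write $\tth_X$ for the restriction of $\tth'$ to $\GL_F(X)$. It is semisimple, by Proposition \ref{prop:ss}(iii).

\emph{Step 1: the centralizer of $\beta'$.} The character $\tth_V$ is a lift of $\theta$, so has endo-parameter $\tft$. An element $a$ of $\GL_F(W)$ corresponds to the element $a\sigma(a)$ of $M_1$, and $\tth'$ is $\sigma$-invariant. Hence
\begin{equation}\label{eq:square}
\theta_\rho=\tth_W^{\,2}.
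\end{equation}
So the endo-parameter of $\tth_W$ is a multiple of $c$, and that of $\tth_{W^*}=\tth_W\circ\sigma$ is a multiple of $\sigma(c)$. By general position, no endo-class occurs in two of the three characters $\tth_W$, $\tth_V$, $\tth_{W^*}$.

Each block of $\beta'$ is the direct sum of its intersections with $W$, $V$ and $W^*$. By Proposition \ref{prop:ss}(iii), only one of these intersections is non-zero. Thus $W$, $V$ and $W^*$ are sums of blocks, and are preserved by the centralizer of $\beta'$ in $\GL_F(V')$.

\emph{Step 2: three volume formulas.} Put $\bar\fz=\Hom_F(W,W^*)^\sigma$, and
\begin{align*}
v_2&=\vol\bigl(\fJ^1\cap\Hom_F(V,W)\bigr)\,\vol\bigl(\fH^1\cap\Hom_F(W,V)\bigr),\\
v_3&=\vol(\fJ^1\cap\fz)\,\vol(\fH^1\cap\bar\fz).
\end{align*}
By Step 1, the hypothesis on the centralizer in Corollary \ref{cor:volume} holds in each of the following three cases.

In $G_2$ we use the semisimple character $\tth_{W\oplus V}^{\,2}$. Its lattices are the intersections of $\fH^1$ and $\fJ^1$ with $\End_F(W\oplus V)$. By \eqref{eq:square}, its restriction to $M_2$ is $\theta_\rho\otimes\tth_V^{\,2}$. Choose an irreducible representation $\Pi'$ of $\tG$ containing $\tth_V^{\,2}$. Then
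\[
\mu(\rho_s\otimes\Pi')^{-1}=v_2.
\]

In $G_3$ we use the restriction of the $\sigma$-invariant character $\tth_{W\oplus W^*}$. Its restriction to $M_3$ is $\theta_\rho$, so
\[
\mu(\rho_s)^{-1}=v_3.
\]

In $G_1$ we use $\theta'$, and obtain
\[
\mu(\rho_s\otimes\pi)^{-1}=\vol(J^1\cap N_1)\,\vol(H^1\cap\bar N_1).
\]

\emph{Step 3: comparison.} The lattice $\fJ^1$ is closed under multiplication, and $2$ is a unit. The inverse of $\exp$ on $N_1$ is $1+Y\mapsto Y-\frac12Y^2$. Hence $\exp(Y)$ lies in $J^1\cap N_1$ if and only if $Y\in\fJ^1$, for $Y$ in the Lie algebra of $N_1$. Further, $\fJ^1$ is $\sigma$-stable and is the direct sum of its matrix blocks with respect to $W\oplus V\oplus W^*$. So \eqref{eq:exp} restricts to a bijection
\[
\bigl(\fJ^1\cap\Hom_F(V,W)\bigr)\times(\fJ^1\cap\fz)\longrightarrow J^1\cap N_1.
\]
The same argument applies to $\fH^1$ and $\bar N_1$. With our choice of measures, it follows that $\mu(\rho_s\otimes\pi)^{-1}=v_2v_3$. This proves the theorem for $\Pi'$.

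Finally, $\Pi$ and $\Pi'$ both have endo-parameter $\tft^{\,2}$. By Theorem \ref{thm:BH} their parameters are isomorphic on $\Wild_F$, and are wildly disjoint from $\phi_\rho$. Thus $\mu(\rho_s\otimes\Pi)=\mu(\rho_s\otimes\Pi')$, by \eqref{eq:Gamma} and \eqref{eq:Shahidi}.
\end{proof}

\section{The ramification theorem}\label{sec:ram}

\subsection{Swan conductors of pairs}
Representations in general position suffice to detect wild inertia.

\begin{proposition}\label{prop:detect}
Let $x$ be a virtual representation of $\Weil_F$ of dimension zero, and $\xi$ a representation of $\Weil_F$. Suppose that $\sw(\tau\otimes x^\vee)=0$ for every irreducible $\tau$ which is wildly disjoint from $\tau^*$ and from $\xi$. Then the restriction of $x$ to $\Wild_F$ is zero.
\end{proposition}

\begin{proof}
For $u>0$ put $\langle a,b\rangle_u=\dim\Hom_{\Weil_F^u}(a,b)$, and extend this bilinearly to virtual representations. Since $\dim x=0$, formula \eqref{eq:swan} gives
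\begin{equation}\label{eq:integral}
\sw(a\otimes x^\vee)=-\int_0^\infty\langle a,x\rangle_u\,du
\end{equation}
for every virtual representation $a$. Write $x=x_1-x_2$ with $x_1,x_2$ representations, and put $D=\dim x_1+\dim x_2$. If $a$ is a representation, then $|\langle a,x\rangle_u|\leqslant D\dim a$.

We first show that $\sw(a\otimes x^\vee)=0$ for \emph{every} representation $a$. Let $\delta>0$ be so small that $\Weil_F^\delta$ and $\Wild_F$ have the same image in $\GL(a\oplus a^*\oplus\xi)$. Then they have the same fixed vectors in $a^\vee\otimes\xi$, and in $a^\vee\otimes a^*$. By Lemma \ref{lem:small} there is a representation $\alpha\neq0$ of $\Weil_F$ which is trivial on $\Weil_F^\delta$ and wildly disjoint from $\alpha^*$. The representations $\alpha$ and $\alpha\otimes(\alpha^*)^\vee$ are then trivial on $\Weil_F^\delta$, and have no non-zero $\Wild_F$-fixed vector. Therefore
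\begin{align*}
\Hom_{\Wild_F}(a\otimes\alpha,\xi)&=\Hom_{\Wild_F}(\alpha,a^\vee\otimes\xi)=0,\\
\Hom_{\Wild_F}(a\otimes\alpha,(a\otimes\alpha)^*)&=\Hom_{\Wild_F}(\alpha\otimes(\alpha^*)^\vee,a^\vee\otimes a^*)=0.
\end{align*}
So the hypothesis applies to every irreducible component of $a\otimes\alpha$, and $\sw(a\otimes\alpha\otimes x^\vee)=0$. For $u\geqslant\delta$ we have $\langle a\otimes\alpha,x\rangle_u=\dim\alpha\cdot\langle a,x\rangle_u$. Comparing \eqref{eq:integral} for $a$ and for $a\otimes\alpha$, we find
\[
|\sw(a\otimes x^\vee)|=\left|\int_0^\delta\Bigl(\langle a,x\rangle_u-\frac{\langle a\otimes\alpha,x\rangle_u}{\dim\alpha}\Bigr)du\right|\leqslant2\delta D\dim a.
\]
As $\delta$ can be arbitrarily small, $\sw(a\otimes x^\vee)=0$.

Taking $a=x_1$ and $a=x_2$ gives $\int_0^\infty\langle x,x\rangle_u\,du=0$. The integrand is non-negative. For all small $u$ it equals the sum of the squares of the multiplicities in $x|_{\Wild_F}$. These multiplicities therefore vanish.
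\end{proof}

\subsection{The main theorem}
We fix a Langlands correspondence for $G$, in the sense of \S\ref{ss:LLC}.

\begin{theorem}\label{thm:main}
Let $\pi$ be an irreducible representation of $G$ with endo-parameter $\ft$. Then, as virtual representations of $\Wild_F$,
\[
\phi_\pi|_{\Wild_F}=\varrho(\tft^{\,2})+(d-\dim V)\,\one.
\]
\end{theorem}

\begin{proof}
Choose an irreducible representation $\Pi$ of $\tG$ with endo-parameter $\tft^{\,2}$. Let $\pi_0$ and $\Pi_0$ be the trivial representations of $G$ and $\tG$. Both contain the trivial semisimple character, attached to $\beta=0$. So if $\ft_0$ is the endo-parameter of $\pi_0$, then that of $\Pi_0$ is $\tft_0^{\,2}$. The parameters $\phi_{\pi_0}$ and $\phi_{\Pi_0}$ are trivial on $\Wild_F$, the first by (L2). Put
\[
x=(\phi_\pi-\phi_{\pi_0})-(\phi_\Pi-\phi_{\Pi_0}),\qquad\xi=\phi_\pi\oplus\phi_\Pi\oplus\one.
\]
Then $\dim x=0$.

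Let $\tau$ be an irreducible representation of $\Weil_F$ which is wildly disjoint from $\tau^*$ and from $\xi$. Let $\rho$ be the cuspidal representation with parameter $\tau$. It is in general position with respect to both $\ft$ and $\ft_0$. We apply Theorem \ref{thm:factor} to $(\pi,\Pi)$ and to $(\pi_0,\Pi_0)$, and divide. The factor $\mu(\rho_s)$ cancels, leaving
\[
\frac{\mu(\rho_s\otimes\pi)}{\mu(\rho_s\otimes\pi_0)}=\frac{\mu(\rho_s\otimes\Pi)}{\mu(\rho_s\otimes\Pi_0)}.
\]
By (L1) and \eqref{eq:Gamma}, the left side is $q$ raised to the power $\sw(\tau\otimes\phi_\pi^\vee)-\sw(\tau\otimes\phi_{\pi_0}^\vee)$. By \eqref{eq:Shahidi} and \eqref{eq:Gamma}, the right side is $q$ raised to the power $\sw(\tau\otimes\phi_\Pi^\vee)-\sw(\tau\otimes\phi_{\Pi_0}^\vee)$. Hence $\sw(\tau\otimes x^\vee)=0$.

Proposition \ref{prop:detect} now shows that $x$ vanishes on $\Wild_F$. Since $\phi_\Pi|_{\Wild_F}\simeq\varrho(\tft^{\,2})$, this is the assertion.
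\end{proof}

\begin{corollary}\label{cor:bij}
There is a unique bijection from the set of unrefined endo-parameters for $G$ to the set of isomorphism classes of the representations $\phi_\pi|_{\Wild_F}$ which, for every irreducible $\pi$, sends the unrefined endo-parameter of $\pi$ to $\phi_\pi|_{\Wild_F}$. In particular:
\begin{enumerate}[(i)]
\item all members of an $L$-packet of $G$ have the same unrefined endo-parameter;
\item the map $\pi\mapsto\phi_\pi|_{\Wild_F}$ is constant on the irreducible complex representations in each $\overline{\mathbb Z}[1/p]$-block of $G$.
\end{enumerate}
\end{corollary}

\begin{proof}
Every endo-parameter is that of some irreducible representation. The map $\tft\mapsto\varrho(\tft^{\,2})$ is injective, by Theorem \ref{thm:BH} and because squaring permutes the endo-classes. So the bijection and (i) follow from Theorem \ref{thm:main}. For (ii), the blocks are indexed by the endo-parameters for $G$, by \cite[Theorem 1.1]{HKSS2}.
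\end{proof}

\subsection{Depth}
We normalize the Moy--Prasad filtrations of $G$ by the valuation of $F_0$. The \emph{depth} of $\phi_\pi$ is the infimum of the $u>0$ such that $\phi_\pi$ is trivial on $\Weil_{F_0}^u$. As $F/F_0$ is tame, $\Weil_{F_0}^u=\Weil_F^{eu}$, where $e=e(F/F_0)$. The standard representation of the dual group is faithful, so this is the usual depth of the Langlands parameter.

\begin{theorem}\label{thm:depth}
For every irreducible representation $\pi$ of $G$, the depths of $\pi$ and $\phi_\pi$ are equal.
\end{theorem}

\begin{proof}
Let $\theta$ be a semisimple character in $\pi$, attached to a stratum $[\Lambda,n,0,\beta]$, with $n=0$ if $\beta=0$. Let $\tth$ be its lift, and let $\Pi$ be an irreducible representation of $\tG$ containing $\tth^2$. Write $e(\Lambda)$ for the period of $\Lambda$ over $F$, and put $r=n/e(\Lambda)$.

The filtrations of $G$ and $\tG$ defined by $\Lambda$ are Moy--Prasad filtrations \cite{Lem}. If $\beta=0$, then $\pi$ and $\Pi$ have depth zero. If $\beta\ne0$, the strata $[\Lambda,n,n-1,\beta]$ and $[\Lambda,n,n-1,2\beta]$ are fundamental. On the $n$th filtration subgroups, $\theta$ and $\tth^2$ restrict to the characters defined by these strata, which are unrefined minimal $K$-types. By \cite[Theorem 5.2]{MP}, in both cases $\pi$ has depth $r/e$, and $\Pi$ has depth $r$ relative to $F$.

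The Langlands correspondence for $\tG$ preserves depth \cite{ABPS}. So $r$ is the infimum of the $u>0$ such that $\phi_\Pi$ is trivial on $\Weil_F^u$. By Theorem \ref{thm:main}, the restrictions of $\phi_\pi$ and $\phi_\Pi$ to $\Wild_F$ differ only by trivial summands. Hence $\phi_\pi$ has depth $r/e$.
\end{proof}

\appendix
\section{Representations of small slope}\label{app}

We construct the representations used to perturb parameters in Proposition \ref{prop:detect}.

\begin{lemma}\label{lem:small}
For every $\delta>0$ there is a non-zero representation $\alpha$ of $\Weil_F$ which is trivial on $\Weil_F^\delta$ and wildly disjoint from $\alpha^*$.
\end{lemma}

\begin{proof}
Let $q_0$ be the cardinality of the residue field of $F_0$, and $\varpi$ a uniformizer of $F_0$. Choose an odd integer $m>2/\delta$ prime to $p$. Choose an even integer $f$ such that $2m$ divides $q_0^f-1$ and $2mf<q_0^{f/2}$. Let $T$ be obtained from the unramified extension of $F_0$ of degree $f$ by adjoining a $2m$th root of $\varpi$. Then $T/F_0$ is a tame Galois extension of degree $2mf$. It contains every quadratic extension of $F_0$, so contains $F$.

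The group $A=(1+\mathfrak p_T^2)/(1+\mathfrak p_T^3)\simeq\mathfrak p_T^2/\mathfrak p_T^3$ is a line over the residue field $k_T$, and $\Gal(T/F_0)$ acts on it semilinearly. For $g\in\Gal(T/F_0)$, the number of characters $\nu$ of $A$ with $\nu\cdot(\nu\circ g)=1$ is the order of the kernel of $1+g$ on $A$. If $g$ lies in the inertia group, it acts by a root of unity of odd order, and this kernel is trivial. Otherwise, the kernel has dimension at most one over the proper subfield of $k_T$ fixed by $g$, so has order at most $q_0^{f/2}$. Since $2mfq_0^{f/2}<q_0^f=|A|$, there is a character $\nu$ of $A$ such that
\begin{equation}\label{eq:nu}
\nu\cdot(\nu\circ g)\ne1\qquad\text{for all }g\in\Gal(T/F_0).
\end{equation}

Extend $\nu$ to a character $\chi$ of $T^\times$ of finite order, and view $\chi$ as a character of $\Weil_T$ by class field theory. It is trivial on $\Weil_T^u$ for $u>2$. Put $\alpha=\Ind_{\Weil_T}^{\Weil_F}\chi$.

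As $T/F$ is tame, $\Wild_T=\Wild_F$ and $\Weil_F^\delta=\Weil_T^{e(T/F)\delta}$. We have $e(T/F)\delta\geqslant m\delta>2$, so $\alpha$ is trivial on $\Weil_F^\delta$. On $\Wild_F$, the representation $\alpha$ is a sum of $\Gal(T/F_0)$-conjugates of $\chi$, and $\alpha^*$ is a sum of inverses of such conjugates. The reciprocity map sends $\Wild_T$ onto $1+\mathfrak p_T$, so \eqref{eq:nu} shows that $\alpha$ and $\alpha^*$ are wildly disjoint.
\end{proof}

\end{document}
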